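\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.85cm,bottom=2.85cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ha}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Per}{{\rm Per}_s}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Nul}{{\rm Nul}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}

\title[Morse index, area and topology of $s$-minimal surfaces]{The Morse index of $s$-minimal surfaces controls their area and topology}
\author{Claude}
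\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a smooth $s$-minimal hypersurface of Morse index $I$ in a closed Riemannian $n$-manifold. We show that its area is at most $C(1+I)^{1/n}$, in every dimension. Its total Betti number is at most $C(1+I)$ for $n\le4$ and every $s\in(0,1)$, and for $n\le 8$ if $s$ is close to $1$. In dimension three, $1+I$ is comparable to a scale-invariant total curvature of $\Sigma$. The constants depend only on $s$ and on the ambient manifold, which is arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the Morse index of a nonlocal minimal hypersurface bounds its area with the optimal power and, in low dimensions, bounds its topology linearly. For classical minimal hypersurfaces, a linear bound of the first Betti number by the index is the subject of a conjecture of Schoen and Marques--Neves, which assumes positive Ricci curvature (see \cite{ACS}). Without some assumption the classical index does not even control the area: a flat torus contains stable minimal hypersurfaces of arbitrarily large area. For the $s$-perimeter no assumption is needed.

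The closest earlier results are collected in the following table, where $I$ is the index and $n$ the ambient dimension.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|}
\hline
 & \textbf{Hypersurfaces} & \textbf{Estimate}\\ \hline
\cite{GNY,CM} & Minimal, complete, embedded in $\R^3$ & $I$ comparable to the total curvature\\ \hline
\cite{ACS} & Minimal, special ambient manifolds & $b_1\le CI$\\ \hline
\cite{Song} & Minimal, area $\le A$, $3\le n\le7$ & $\sum b_i\le C(A)(1+I)$\\ \hline
\cite{CSV} & $s$-minimal, stable & Local area bound\\ \hline
\cite{CFSYau,FS} & $s$-minimal, $I\le m$ & Area and regularity bounds $C(m)$\\ \hline
\end{tabular}
\end{center}

Throughout, $(M^n,g)$ is closed and connected, $n\ge2$, and $s\in(0,1)$. Following \cite{CRS,CFSfrac}, set
\[
\Per(E)=\iint_{E\times E^c}K(x,y)\,dx\,dy,\qquad K(x,y)=c_{n,s}\int_0^\infty H_t(x,y)\,\frac{dt}{t^{1+s/2}},
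\]
where $H_t$ is the heat kernel and $c_{n,s}$ is such that $K=|x-y|^{-n-s}$ in $\R^n$. A \emph{smooth $s$-minimal surface} is a smooth domain $E$, with $\Sigma=\partial E\ne\emptyset$, which is stationary for $\Per$ along the flows of vector fields. The second variation is then a quadratic form $Q$ in the normal velocity. We write $\Ind(E)$ and $\Nul(E)$ for its index and nullity, and $b(\Sigma)$ for the sum of the Betti numbers of $\Sigma$ over $\mathbb Z_2$.

\begin{definition}[Critical dimension]\label{def: nstar}
We denote by $n_s^*$ the least $n\ge3$ for which $\R^n$ contains a non-flat cone that is smooth, $s$-minimal and stable in $\R^n\setminus\{0\}$.
\end{definition}

A cutoff shows that such a cone is stationary and stable also across its vertex. Thompson \cite{Tho} proved that $n_s^*\ge4$ for every $s$, after \cite{CCS} for $s$ near $1$ and \cite{Tsi} for $s$ near $0$. Moreover $n_s^*=8$ for $s$ near $1$ by \cite{DSTV}, and $n_s^*\le7$ for $s$ near $0$ by \cite{DPW}. In the plane, Caselli \cite{Cas} found $s_\circ>0$ such that, for $s<s_\circ$, every $s$-minimal cone stable in $\R^2\setminus\{0\}$ is a half-plane. We do not determine $n_s^*$ here. Our first theorem holds up to and including the critical dimension, so it covers four-manifolds regardless of whether $\R^4$ contains non-flat stable cones.

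\begin{theorem}\label{thm: main}
There is $C=C(M,g,s)$ such that every smooth $s$-minimal surface $E\subset M$ satisfies
\begin{equation}\label{eq: main area}
\ha^{n-1}(\Sigma)\le C\big(1+\Ind(E)\big)^{1/n},\qquad \Per(E)\le C\big(1+\Ind(E)\big)^{s/n}.
\end{equation}
If $2\le n\le n_s^*$, then also
\begin{equation}\label{eq: main betti}
b(\Sigma)\le C\big(1+\Ind(E)\big).
\end{equation}
In particular, \eqref{eq: main betti} holds for $n\le4$ and every $s\in(0,1)$, and for $n\le8$ and $s$ close to $1$.
\end{theorem}

The topology cannot bound the index in return. In $\R^n/\mathbb Z^n$ the sets $\{\sin(2\pi k\cdot x)>0\}$, with $k\in\mathbb Z^n$ primitive, are $s$-minimal by symmetry. Their boundary consists of two tori, while their index diverges as $|k|\to\infty$ by \eqref{eq: main area}. The quantity that matches the index is the following one.

\begin{definition}[Regularity scale]\label{def: r}
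Fix a small $r_0=r_0(M,g)>0$. For $x\in\Sigma$, let $\rr(x)$ be the supremum of the $r\le r_0$ such that, in suitable normal coordinates at $x$, the set $E$ coincides in $B_r(x)$ with the subgraph of a function $h$ on the disc of radius $r$, with $h(0)=|\nabla h(0)|=0$ and $r^{s/2}[\nabla h]_{C^{s/2}}\le1/10$. We set
\[
\NN(\Sigma)=\int_\Sigma \rr^{\,1-n}\,d\ha^{n-1}.
\]
\end{definition}

Thus $\NN(\Sigma)$ counts the graphical patches needed to cover $\Sigma$. It scales like the total curvature $\int_\Sigma|A|^{n-1}$, and it also detects sheets that are close to each other.

\begin{theorem}\label{thm: two sided}
Assume that
\begin{equation}\label{eq: subcritical}
3\le n<n_s^*,\qquad\text{or}\qquad n=2\ \text{ and }\ s<s_\circ .
\end{equation}
Then there is $C=C(M,g,s)$ such that every smooth $s$-minimal surface $E\subset M$ satisfies
\[
C^{-1}\NN(\Sigma)\le 1+\Ind(E)\le 1+\Ind(E)+\Nul(E)\le C\NN(\Sigma).
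\]
The last inequality holds for all $n\ge 2$ and $s\in(0,1)$.
\end{theorem}

Assumption \eqref{eq: subcritical} includes all three-manifolds, for every $s$. In that case the genus, the number of components and the nullity are all at most linear in the index.

\subsection{Min-max surfaces}

Caselli, Florit-Simon and Serra \cite{CFSYau} constructed, for every $p\ge1$, an $s$-minimal surface $E_p\subset M$ of index at most $p$ with
\begin{equation}\label{eq: widths}
C^{-1}p^{s/n}\le\Per(E_p)\le Cp^{s/n}.
\end{equation}
It has finite perimeter and solves the $s$-minimal surface equation in the viscosity sense. It is smooth under \eqref{eq: subcritical} (see \cite{Cas} for $n=2$), and it is smooth outside a finite set if $n=n_s^*$. Our results describe these surfaces as $p\to\infty$, for every metric.

\begin{corollary}\label{cor: minmax}
Assume \eqref{eq: subcritical} or $n=n_s^*$. Then
\[
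1+\Ind(E_p)\ge C^{-1}p,\qquad b(\partial E_p)+\#\,{\rm Sing}(\partial E_p)\le Cp .
\]
Under \eqref{eq: subcritical}, moreover, $C^{-1}p\le\NN(\partial E_p)\le Cp$ and $\Nul(E_p)\le Cp$.
\end{corollary}

By \eqref{eq: widths} and the interpolation inequality $\Per(E)\le C\ha^{n-1}(\Sigma)^s$, the exponents in \eqref{eq: main area} cannot be lowered on any manifold for which \eqref{eq: subcritical} holds.

\subsection{On the proof}

Variations with disjoint supports are not orthogonal for $Q$. In \cite{CFSYau} this is handled, for a fixed index bound, by the notion of almost stability. We measure instability by the $L^1$ norm of the variation, as they do, and sum the cross terms over all positions and scales by a Schur test. This loses nothing as the number of variations grows. It gives a set of at most $1+\Ind(E)$ points, away from which $E$ is almost stable in every Whitney ball. The argument of \cite{CSV} then yields \eqref{eq: main area}.

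For the topology, we cut $M$ into $O(1+\Ind(E))$ pieces, each of which has bounded geometry or is a conical annulus. Decompositions of this kind appear in the classical theory in \cite{Song,Ede}, and we count non-conical scales as in \cite{CN}. Below the critical dimension every non-flat conical annulus is unstable at each of its scales. This is where we need the classification of cones that are stable only \emph{away from the vertex}. The use of annuli to bound an index from below goes back to Korevaar and to \cite{GNY}. The upper bound in Theorem~\ref{thm: two sided} is a nonlocal counterpart of \cite{CT}.

\section{Preliminary tools}

Constants $c,C>0$ depend only on $(M,g,s)$ and on parameters already fixed. We write $d$ for the distance, $\nu$ for the outer normal, $\|\cdot\|_1$ for the norm of $L^1(\Sigma)$, and
\[
\Theta(x,r)=r^{1-n}\ha^{n-1}(\Sigma\cap B_r(x)).
\]
The radius $r_0$ is much smaller than the injectivity radius. We use the standard interpolation inequality
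\begin{equation}\label{eq: interp}
\int_{B_r(x)}\int_M\frac{|\chi_E(y)-\chi_E(y')|}{d(y,y')^{n+\sigma}}\,dy'dy\le C_\sigma\, r^{n-\sigma}\big(1+\Theta(x,2r)\big),\qquad \sigma\in(0,1),\ r\le r_0.
\end{equation}

\subsection{The kernel and the second variation}

Up to a constant, $K$ is the kernel of $(-\Delta)^{s/2}$, a classical pseudodifferential operator. By \cite{See,CFSfrac}, it is smooth off the diagonal, $Kd^{n+s}\to1$ uniformly as $d\to0$, and
\begin{equation}\label{eq: kernel}
\lambda^{-1}d^{-n-s}\le K\le\lambda d^{-n-s},\qquad |\partial_x^\alpha\partial_z^\beta [K(x,x+z)]|\le C_{\alpha\beta}|z|^{-n-s-|\beta|},
\end{equation}
the second bound being in normal coordinates. For a vector field $X$ put
\[
\LL_XK={\rm div}_x\big(K X(x)\big)+{\rm div}_y\big(KX(y)\big).
\]
A change of variables gives the first variation and, at a stationary set, the polarized second variation:
\begin{equation}\label{eq: variations}
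\delta\Per(E)[X]=\iint_{E\times E^c}\LL_XK,\qquad \delta^2\Per(E)[X,Y]=\iint_{E\times E^c}\LL_Y\LL_XK .
\end{equation}
The integrands vanish unless one of the two points is in the support of $X$. By \eqref{eq: kernel},
\begin{equation}\label{eq: LXK}
|\nabla^jX|\le Cr^{-j}\ \ (j\le3)\quad\Longrightarrow\quad|\LL_X^kK|\le Cr^{-k}K\ \ (k=1,2).
\end{equation}

The second variation formula (\cite{DPW,FFMMM} in $\R^n$, \cite{FS} on manifolds) reads $\delta^2\Per(E)[X,X]=Q(X\cdot\nu)$, where
\begin{equation}\label{eq: Q}
Q(\xi)=\iint_{\Sigma\times\Sigma}K(x,y)\big(\xi(x)-\xi(y)\big)^2-\int_\Sigma V\xi^2
\end{equation}
and $V$ is a locally bounded function. In $\R^n$ one has $V(x)=\int_\Sigma K(x,y)|\nu(x)-\nu(y)|^2dy$. We need no information on $V$ in $M$. Lipschitz test functions are allowed, by approximation. From \eqref{eq: Q},
\begin{align}
Q(\xi)-Q(|\xi|)&=8\iint K\,\xi^+(x)\,\xi^-(y),\label{eq: abs}\\
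Q(\xi,\zeta)&=-2\iint K\,\xi(x)\,\zeta(y)\qquad\text{if $\xi,\zeta$ have disjoint supports}.\label{eq: cross}
\end{align}

\subsection{The monotonicity formula}

Let $U(x,z)=\int_MP_z(x,y)\chi_E(y)\,dy$ be the Caffarelli--Silvestre extension to $M\times(0,\infty)$, where $P_z$ is a multiple of $z^s\int_0^\infty H_t\,e^{-z^2/4t}\,t^{-1-s/2}dt$. Let $\widetilde B_r(x)$ be the half-ball centered at $(x,0)$ and $\rho$ the distance from its center.

\begin{theorem}[{\cite[Theorem 3.4]{CFSfrac}}]\label{thm: mon}
There is $\kappa=\kappa(M,g)\ge0$ such that, for every stationary set $E$, the function
\[
\Phi(x,r)=e^{\kappa r}r^{s-n}\int_{\widetilde B_r(x)}z^{1-s}|\nabla U|^2
\]
satisfies
\[
\Phi(x,b)-\Phi(x,a)\ge\int_{\widetilde B_b(x)\setminus\widetilde B_a(x)}z^{1-s}\rho^{s-n}|\partial_\rho U|^2,\qquad 0<a<b\le r_0 .
\]
\end{theorem}

At a smooth point $E$ blows up to a half-space. Hence Fatou's lemma and Theorem~\ref{thm: mon} give
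\begin{equation}\label{eq: lower density}
\Phi(x,r)\ge\theta_0\qquad\text{for }x\in\Sigma,
\end{equation}
where $\theta_0>0$ is the value of $\Phi$ for a Euclidean half-space.

We also need to know that the energy does not concentrate near $\{z=0\}$. Gaussian bounds for $H_t$ give $P_z+z|\nabla P_z|\le Cz^s(z+d)^{-n-s}$ for $z\le1$, so that
\begin{equation}\label{eq: gradU}
|\nabla U(x,z)|\le Cz^{s-1}\int_M\frac{|\chi_E(y)-\chi_E(x)|}{(z+d(x,y))^{n+s}}\,dy\le\frac Cz .
\end{equation}
Fix $\sigma$ with $s<\sigma<\min\{1,2s\}$. By Cauchy--Schwarz, the square of the integral in \eqref{eq: gradU} is at most $Cz^{\sigma-2s}\int|\chi_E(y)-\chi_E(x)|d^{-n-\sigma}dy$. Then \eqref{eq: interp} gives
\begin{equation}\label{eq: strip}
\int_{B_r(x)\times(0,\eta r)}z^{1-s}|\nabla U|^2\le C\eta^{\sigma-s}r^{n-s}\big(1+\Theta(x,2r)\big),\qquad 0<\eta\le1 .
\end{equation}

\subsection{The regularity scale}

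\begin{theorem}[{\cite{CRS}, \cite[Theorem 4.14]{CFSYau}}]\label{thm: flat}
For each $\alpha\in(0,s)$ there is $\tau>0$ with the following property. Let $E$ be a viscosity solution of the $s$-minimal surface equation, $x\in\partial E$ and $r\le\tau$. Suppose that $\{x_n<-\tau r\}\subset E\subset\{x_n<\tau r\}$ in $B_r(x)$, in normal coordinates. Then $\partial E\cap B_{r/2}(x)$ is a single $C^{1,\alpha}$ graph, with uniform scale-invariant estimates.
\end{theorem}

In that situation, with $\alpha\ge s/2$, we have $\rr\ge cr$ on $\partial E\cap B_{r/4}(x)$. In $\R^n$, a solution that is locally $C^{1,\alpha}$ for all $\alpha<s$ is smooth, by the bootstrap of \cite{BFV}.

A change of normal coordinates shows that $\rr(y)\ge c\,\rr(x)$ for $y\in\Sigma\cap B_{\rr(x)/2}(x)$. Therefore the $1$-Lipschitz function
\begin{equation}\label{eq: varrho}
\varrho(x)=\inf_{y\in\Sigma}\big(\rr(y)+d(x,y)\big)\qquad\text{satisfies}\qquad c\,\rr\le\varrho\le\rr\ \text{ on }\Sigma .
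\end{equation}

\section{Localization of the index and the area bound}

The following lemma replaces the orthogonality of variations with disjoint supports. Its constant does not depend on the number of variations.

\begin{lemma}\label{lem: schur}
For all $\gamma,\theta>0$ there is $L$ with the following property. Let $\xi_1,\dots,\xi_N$ be nonzero Lipschitz functions on $\Sigma$, with $\xi_i$ supported in $B_{r_i}(x_i)$, $r_i\le r_0$, and
\[
Q(\xi_i)\le-\gamma\, r_i^{-n-s}\|\xi_i\|_1^2 .
\]
Put $\Delta_{ij}=d(x_i,x_j)+r_i+r_j$, and assume that for $i\ne j$
\[
\dist({\rm supp}\,\xi_i,{\rm supp}\,\xi_j)\ge\theta\Delta_{ij},\qquad h_{ij}:=\frac{\Delta_{ij}^2}{r_ir_j}\ge L .
\]
Then $N\le\Ind(E)$.
\end{lemma}

\begin{proof}
Normalize $\|\xi_i\|_1=r_i^{(n+s)/2}$. Then $Q(\xi_i)\le-\gamma$, and \eqref{eq: cross} gives, for $i\ne j$,
\[
|Q(\xi_i,\xi_j)|\le C_\theta\, h_{ij}^{-(n+s)/2}\le C_\theta L^{-s/4}\,h_{ij}^{-n/2-s/4}.
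\]
Fix $i$ and a dyadic number $t$. If $L\ge25$, the centers $x_j$ with $t\le r_j<2t$ are $t$-separated. Comparing the sum with an integral,
\[
\sum_{t\le r_j<2t}h_{ij}^{-n/2-s/4}r_j^{n/2}
\le Cr_i^{n/2}(r_it)^{s/4}\int_M\frac{dy}{(d(x_i,y)+r_i+t)^{n+s/2}}
\le Cr_i^{n/2}\frac{(r_it)^{s/4}}{(r_i+t)^{s/2}} .
\]
The sum over all dyadic $t$ is at most $Cr_i^{n/2}$. By Schur's test with weights $r_i^{n/2}$, the off-diagonal part of the matrix $Q(\xi_i,\xi_j)$ has norm at most $C_\theta L^{-s/4}$. For $L$ large this is less than $\gamma$, and the matrix is negative definite.
\end{proof}

Set $\gamma_0=\lambda^{-1}2^{-n-s}$. We call a ball $B_r(x)$, $r\le r_0$, \emph{bad} if it supports a nonzero Lipschitz function $\xi$ on $\Sigma$ with $Q(\xi)\le-\gamma_0r^{-n-s}\|\xi\|_1^2$. We call a ball of radius at most $r_0$ \emph{tame} if it contains no bad ball.

\begin{proposition}\label{prop: Z}
There is $c_1\in(0,1)$ such that, for every $E$, there is a set $Z\subset M$ with $1\le\#Z\le1+\Ind(E)$ for which
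\[
B_{2c_1\dist(x,Z)}(x)\ \text{ is tame for every }x\in M\setminus Z .
\]
\end{proposition}

\begin{proof}
Let $L\ge3$ be given by Lemma~\ref{lem: schur} for $\gamma=\gamma_0$ and $\theta=1/2$. Say that $B_r(x)$ and $B_{r'}(x')$ are \emph{apart} if $d(x,x')\ge L(r+r')$. By the lemma, at most $\Ind(E)$ bad balls can be pairwise apart.

Fix $k$ and consider the bad balls of radius at least $1/k$. Select balls $B_{r_i}(x_i)$ one at a time: among those that are apart from all previous ones, take one whose radius is at most twice the infimum. The process stops after at most $\Ind(E)$ steps. Given a bad ball $B_r(x)$ with $r\ge1/k$, consider the first selected ball from which it is not apart. Since $B_r(x)$ was a candidate at that step, $r_i\le2r$, and so $d(x,x_i)\le3Lr$.

Let $Z_k$ consist of the selected centers and one arbitrary point, and let $Z$ be a subsequential Hausdorff limit of the $Z_k$. Every bad ball $B_r(x)$ satisfies $\dist(x,Z)\le3Lr$. Hence a ball $B_R(y)$ that contains a bad ball has $\dist(y,Z)\le(3L+1)R$. It remains to choose $c_1$ with $2c_1(3L+1)<1$ and $2c_1\diam(M)\le r_0$.
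\end{proof}

For $\xi$ supported in a ball of radius $r$, \eqref{eq: abs} and \eqref{eq: kernel} give
\[
Q(\xi)-Q(|\xi|)\ge2\gamma_0r^{-n-s}\Big(\|\xi\|_1^2-\big(\textstyle\int_\Sigma\xi\big)^2\Big).
\]
If the ball is not bad, it follows that
\begin{equation}\label{eq: tame}
Q(\xi)\ge\gamma_0r^{-n-s}\Big(\|\xi\|_1^2-2\big(\textstyle\int_\Sigma\xi\big)^2\Big).
\end{equation}
In particular, $Q$ has index at most one in a tame ball. The argument of \cite{CSV} now applies.

\begin{lemma}\label{lem: BV}
If $B_{2r}(x)$ is tame, then $\Theta(x,r)\le C$. Moreover, for every constant unit vector $e$ in normal coordinates at $x$,
\begin{equation}\label{eq: interaction}
\iint_{(\Sigma\cap B_{r/4}(x))^2}K(y,y')\,(e\cdot\nu(y))^+(e\cdot\nu(y'))^-\le Cr^{n-2-s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_{4t}(y)\subset B_{2r}(x)$. Let $\eta$ be a standard cutoff between $B_t(y)$ and $B_{2t}(y)$, and put $X=\eta e$ and $\psi=X\cdot\nu$. By \eqref{eq: variations}, \eqref{eq: LXK} and \eqref{eq: interp},
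\begin{equation}\label{eq: Qpsi}
Q(\psi)\le Ct^{n-2-s}\big(1+\Theta(y,4t)\big).
\end{equation}
The divergence theorem gives $|\int_\Sigma\psi|\le Ct^{n-1}$. Apply \eqref{eq: tame} to $\psi$ and let $e$ run over the coordinate directions. We obtain $\Theta(y,t)^2\le C(1+\Theta(y,4t))$, and hence
\[
\Theta(y,t)\le\beta\,\Theta(y,4t)+C_\beta\qquad\text{for every }\beta>0 .
\]
Since $\Sigma$ has finite area, Simon's absorption lemma (see \cite{CSV}) gives $\Theta(x,r)\le C$. Finally take $y=x$ and $t=r/4$. Then \eqref{eq: interaction} follows from \eqref{eq: abs}, \eqref{eq: Qpsi} and $Q(|\psi|)\ge-\gamma_0(2t)^{-n-s}\|\psi\|_1^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq: main area}]
Let $D=\dist(\cdot,Z)$ and $N=\#Z$. Cover $M\setminus Z$ by balls $B_{c_1D(x)/2}(x)$ with bounded overlap. By Lemma~\ref{lem: BV},
\[
\ha^{n-1}(\Sigma)\le C\int_M\frac{dx}{D(x)}=C\int_0^\infty\frac{|\{D<t\}|}{t^2}\,dt\le C\int_0^\infty\frac{\min\{1,Nt^n\}}{t^2}\,dt\le CN^{1/n}.
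\]
Summing \eqref{eq: interp} over a cover by balls of radius $r$ gives $\Per(E)\le C(r^{-s}+r^{1-s}\ha^{n-1}(\Sigma))$. Take $r=r_0N^{-1/n}$.
\end{proof}

\section{Conical scales}

We say that $E$ is \emph{tame around $x$ between $a$ and $b$}, where $0\le a<b\le r_0$, if $B_{c_1d(x,y)}(y)$ is tame whenever $a<d(x,y)<b$. Nothing is required inside $B_a(x)$, where the index may be very large. Stationarity nevertheless bounds the energy there.

\begin{lemma}\label{lem: Phi bound}
If $E$ is tame around $x$ between $r/2$ and $2r$, then $\Phi(x,r)\le C$.
\end{lemma}

\begin{proof}
Let $\mathcal D(r)=\int_{\widetilde B_r(x)}z^{1-s}|\nabla U|^2$. Theorem~\ref{thm: mon} gives $\mathcal D(2r)\ge2^{n-s}e^{-\kappa r}\mathcal D(r)\ge\frac32\mathcal D(r)$, as $r_0$ is small. Thus $\mathcal D(r)$ is at most twice the energy in $\widetilde B_{2r}\setminus\widetilde B_r$. On the part of this set where $z\ge c_1r/8$, use \eqref{eq: gradU}. The rest lies above $\{r/2<d(x,\cdot)<2r\}$, which is covered by $C$ balls of radius $c_1r/8$ centered in it. There use \eqref{eq: strip} and Lemma~\ref{lem: BV}.
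\end{proof}

A \emph{blow-up sequence} consists of smooth $s$-minimal surfaces $E_j\subset M$, points $x_j$ and radii $r_j\to0$, such that $E_j$ is tame around $x_j$ between $r_j/R_j$ and $R_jr_j$ for some $R_j\to\infty$. We rescale the metric by $r_j^{-2}$ and use normal coordinates at $x_j$. This turns $E_j$ into sets $F_j$ in larger and larger balls of $\R^n$. For a limit set $F$, we denote by $\partial F$ the support of $\nabla\chi_F$.

\begin{lemma}\label{lem: compactness}
Up to a subsequence, $F_j\to F$ in $L^1_{\rm loc}(\R^n)$, and:
\begin{itemize}
\item[(a)] $\Phi_{F_j}(y_j,t)\to\Phi_F(y,t)$ if $y_j\to y$, and Theorem~\ref{thm: mon} holds for $F$ with $\kappa=0$;
\item[(b)] $\partial F_j\to\partial F$ locally in the Hausdorff sense;
\item[(c)] the first and second variations along any $X\in C_c^\infty(\R^n\setminus\{0\};\R^n)$ converge to those of $F$.
\end{itemize}
\end{lemma}

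\begin{proof}
By Lemma~\ref{lem: BV} the perimeters are locally bounded in $\R^n\setminus\{0\}$, which gives the $L^1_{\rm loc}$ convergence. The rescaled Poisson kernels converge to the Euclidean one, with the bound preceding \eqref{eq: gradU}. So the extensions converge in $C^1_{\rm loc}(\{z>0\})$. Their energies do not concentrate on $\{z=0\}\setminus\{0\}$ by \eqref{eq: strip}, nor at the origin by Lemma~\ref{lem: Phi bound}. This proves (a).

Each point of $\partial F$ is a limit of points of $\partial F_j$, by the $L^1$ convergence. Conversely, if $\partial F_j\ni y_j\to y$, then $\Phi_F(y,t)\ge\theta_0$ for all $t$, by (a) and \eqref{eq: lower density}. If $\chi_F$ were constant near $y$, then \eqref{eq: gradU} would give $\Phi_F(y,t)=O(t^{2s})$. Hence $y\in\partial F$, which proves (b).

For (c), use \eqref{eq: variations}. By \eqref{eq: kernel}, the rescaled kernels converge to $|x-y|^{-n-s}$ with their derivatives off the diagonal. By \eqref{eq: LXK}, the distant pairs contribute a uniformly small amount. So do the pairs near the diagonal, by \eqref{eq: interp} with $\sigma>s$.
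\end{proof}

\begin{lemma}\label{lem: cones}
Let $2\le n\le n_s^*$, and suppose that the limit $F$ is a cone. Then $\partial F$ is smooth outside the origin, and $\partial F_j$ converges to it there as a single graph, with locally uniform $C^{1,s/2}$ bounds.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of cones $T$, with $0\in\partial T$, that are limits of blow-up sequences in which every fixed ball is eventually tame. Blowing up $F$ at a point $y\in\partial F\setminus\{0\}$, or an element of $\mathcal C$ at any boundary point, produces an element of $\mathcal C$. Indeed, a diagonal argument puts the blow-up in the setting of Lemma~\ref{lem: compactness}, and by (a) its function $\Phi(0,\cdot)$ is constant, so it is a cone. If this tangent cone is a half-space, then (b) and Theorem~\ref{thm: flat} apply to the approximating surfaces in a fixed ball. They give the stated convergence near the point, and the limit is smooth there by \cite{BFV}.

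Suppose that some tangent cone of $F$ at $y\neq0$ is not a half-space. It is invariant along $y$. Among the elements of $\mathcal C$ that are not half-spaces, choose $T=T_0\times\R^k$ with $k\ge1$ maximal, where $T_0\subset\R^m$ and $m=n-k$. Then $m\ge2$. By maximality, all tangent cones of $T$ off the axis $\{0\}\times\R^k$ are half-spaces. So $T$ is smooth off the axis, and the approximating surfaces converge to it in $C^1$ there.

If $m=2$, then $\partial T_0$ is a finite union of rays. Two of them have different normals, since $T_0$ is not a half-plane. Choose $e$ such that $e\cdot\nu$ has opposite signs on these two rays. By Fatou's lemma, the integral in \eqref{eq: interaction} is finite for $T$ in a ball centered on the axis. But the two corresponding half-hyperplanes contribute at least a positive multiple of $\int_0^c\!\int_0^c(t+t')^{-2-s}dt\,dt'=\infty$.

If $m\ge3$, then $T_0$ is $s$-minimal off the origin by (c), and $m<n_s^*$. So there is $\xi\in C_c^\infty(\partial T_0\setminus\{0\})$ with $Q_{T_0}(\xi)<0$. For $\zeta\in C_c^\infty(\R^k)$ and $\zeta_R=\zeta(\cdot/R)$, integrating the kernel along the axis gives
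\begin{align*}
Q_T(\xi\zeta_R)&=c_{n,m,s}\,Q_{T_0}(\xi)\int\zeta_R^2+\iint K\,\xi(x)\xi(y)\big(\zeta_R(x)-\zeta_R(y)\big)^2\\
&=R^k\Big(c_{n,m,s}\,Q_{T_0}(\xi)\int\zeta^2+O(R^{-2})\Big).
\end{align*}
For large $R$, this is negative definite on a two-dimensional space of functions $\zeta$. By (c), the approximating surfaces have index at least two in a fixed ball. This contradicts \eqref{eq: tame}.
\end{proof}

\begin{proposition}\label{prop: conical}
Let $2\le n\le n_s^*$. There is $\ep\in(0,\min\{r_0,1/8\})$ with the following property. Suppose that $r\le\ep^2$, that $E$ is tame around $x$ between $\ep r$ and $r/\ep$, and that
\[
\Phi(x,r/\ep)-\Phi(x,\ep r)\le\ep .
\]
Then
\begin{equation}\label{eq: conical}
\rr(y)\ge\ep r\quad\text{and}\quad|\nu(y)\cdot\nabla_yd(x,y)|\le\tfrac12\qquad\text{for }y\in\Sigma,\ \ r/2\le d(x,y)\le4r .
\end{equation}
Under \eqref{eq: subcritical}, moreover, one of the following holds:
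\begin{itemize}
\item[(F)] $\rr\ge\ep r$ on $\Sigma\cap B_{4r}(x)$;
\item[(U)] some $\xi\ne0$ supported in $\{\ep r<d(x,\cdot)<r/\ep\}$ satisfies $Q(\xi)\le-\ep\, r^{-n-s}\|\xi\|_1^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Otherwise, counterexamples with $\ep_j\to0$ form a blow-up sequence. By Lemma~\ref{lem: compactness}(a), its limit $F$ is a cone, possibly $\emptyset$ or $\R^n$. Lemmas~\ref{lem: compactness}(b) and \ref{lem: cones} give \eqref{eq: conical} for large $j$.

Assume \eqref{eq: subcritical}. If $\partial F=\emptyset$, then (F) is vacuous for large $j$, by (b). If $F$ is a half-space, then (F) follows from (b) and Theorem~\ref{thm: flat}. In the remaining case $F$ is a non-flat cone, smooth and stationary off the origin. A cutoff at scale $t$ changes the first variation by $O(t^{n-1-s})$, so $F$ is stationary in $\R^n$. By Definition~\ref{def: nstar}, or by \cite{Cas} if $n=2$, some $X\in C_c^\infty(\R^n\setminus\{0\};\R^n)$ has negative second variation. By (c) and Lemma~\ref{lem: BV}, the functions $\xi_j=X\cdot\nu_j$ satisfy $\limsup Q(\xi_j)<0$ and $\sup\|\xi_j\|_1<\infty$. Thus (U) holds for large $j$, a contradiction.
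\end{proof}

We fix this $\ep$, and call $r$ a \emph{conical scale at $x$} if the hypotheses of the proposition hold. Let $t_k=2^{-k-1}r_0$ for $k\ge0$.

\begin{corollary}\label{cor: few}
There is $m_0=m_0(M,g,s)$ such that, if $E$ is tame around $x$ between $a$ and $b$, then all but at most $m_0$ of the radii $t_k\in[a,b]$ are conical scales at $x$.
\end{corollary}

\begin{proof}
Discarding a bounded number of radii, we may assume $\ep t_k\ge a$, $t_k/\ep\le b/2$ and $t_k\le\ep^2$. The sum of $\Phi(x,t_k/\ep)-\Phi(x,\ep t_k)$ over these $k$ is at most $C\log(1/\ep)\,\Phi(x,b/2)$. If there is any such $k$, then $a\le b/4$, and this quantity is bounded by Lemma~\ref{lem: Phi bound}. So only boundedly many terms exceed $\ep$.
\end{proof}

\section{The index bounds the topology}\label{sec: topology}

In this section $2\le n\le n_s^*$. Let $W\supset Z$ be a finite set and $D_W=\dist(\cdot,W)$. A \emph{block} is a set $G$ with $\diam(G)\le C\,\dist(G,W)$. A \emph{shell} is a set
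\[
A(w,k)=\{y:\ t_k\le d(y,w)<2t_k\},\qquad w\in W .
\]
A \emph{neck} is a union of shells $A(w,k)$ with the same center and with $k$ in an interval, possibly infinite, such that each $t_k$ is a conical scale at $w$.

\begin{lemma}\label{lem: decomposition}
The set $M\setminus W$ is covered by at most $C\#W$ blocks and at most $C\#W$ pairwise disjoint necks. Every shell of these necks is a block, and every $w\in W$ is the center of one infinite neck.
\end{lemma}

\begin{proof}
We use a net tree, as in \cite{HM}. Choose nested sets $W_0\subset W_1\subset\dots\subset W$ such that $W_k$ is a maximal $(t_k/2)$-separated subset of $W$. For $w\in W_k$, call $(w,k)$ \emph{quiet} if $W_{k+2}\cap B_{8t_k}(w)=\{w\}$.

If $(w,k)$ is not quiet, there is $w'\in W_{k+2}$ with $0<d(w,w')<8t_k$. These two points cannot both belong to $W_{k-4}$, so one of them first appears at a level between $k-3$ and $k+2$. Charge $(w,k)$ to that point. Each point is charged at most $C$ times, because $W_k$ is separated. So there are at most $C\#W$ pairs that are not quiet.

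If $(w,k)$ is quiet, then $W\cap B_{7t_k}(w)\subset B_{t_k/8}(w)$. Hence
\begin{equation}\label{eq: quiet}
D_W(y)\ge\tfrac78\,d(y,w)\qquad\text{on }A(w,k).
\end{equation}
Quiet shells are pairwise disjoint. Indeed, if $A(w,k)$ meets $A(w',k')$ with $k\le k'$, then \eqref{eq: quiet} gives $k'\le k+1$, and quietness gives $w'=w$, so $k'=k$.

Let $y\notin W$. If $\dist(y,W_0)\ge2t_0$, then $y$ lies in the block $\{D_W\ge t_0\}$. Otherwise let $k$ be the largest index with $\dist(y,W_k)<2t_k$. Then $\dist(y,W_{k+1})\ge t_k$. So $y$ belongs to $A(w,k)\cap\{D_W\ge3t_k/4\}$ for some $w\in W_k$, and this set is a block. Thus the quiet shells and $C\#W$ blocks cover $M\setminus W$.

The quiet shells form at most $C\#W$ maximal runs with a fixed center and consecutive indices, and each $w$ has one infinite run. By \eqref{eq: quiet} and Proposition~\ref{prop: Z}, $E$ is tame around the center throughout each run. By Corollary~\ref{cor: few}, each run splits into at most $m_0$ shells, which are blocks, and at most $m_0+1$ necks.
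\end{proof}

When $n=n_s^*$, the curvature can be arbitrarily large inside a tame ball. The next proposition shows that it concentrates around few points.

\begin{proposition}\label{prop: W}
There is a set $W\supset Z$ with $\#W\le C(1+\Ind(E))$ such that $\rr\ge c\,D_W$ on $\Sigma$.
\end{proposition}

\begin{proof}
Call a finite set $P\subset\Sigma$ \emph{sparse} if $\rr(y)<\frac\ep4d(x,y)$ for all distinct $x,y\in P$. We claim that every sparse set has $\#P\le C\#Z$.

Apply Lemma~\ref{lem: decomposition} to $Z$. A neck with center $w$ contains at most one point of $P$. Indeed, if $d(x,w)\le d(y,w)$ and $y\in A(w,k)$, then \eqref{eq: conical} gives $\rr(y)\ge\ep t_k\ge\frac\ep4d(x,y)$.

Each block is a union of $C$ sets $G$ with $\diam(G)\le c_1\dist(G,Z)$. Let $x\in P\cap G$. By Proposition~\ref{prop: Z}, $E$ is tame around $x$ between $0$ and $c_1\dist(x,Z)$. If $y\in P\cap G$ and $t_k\le d(x,y)<2t_k$, then \eqref{eq: conical} and sparseness show that $t_k$ is not a conical scale at $x$. By Corollary~\ref{cor: few}, the set $P\cap G$ has the following property with $m=m_0$: the distances from each of its points to the others lie in at most $m$ dyadic intervals $[t_k,2t_k)$.

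A finite set with this property has at most $C^m$ points. This is clear for $m=0$. If the set has diameter $\Delta>0$, each of its points is at distance at least $\Delta/2$ from another one. Split the set into $C$ subsets of diameter less than $\Delta/4$. Each subset has the property with $m-1$, and induction applies. The claim follows.

Now select points $x_1,x_2,\ldots\in\Sigma$ as follows. The candidates at step $i$ are the $y\in\Sigma$ with $\rr(y)<\frac\ep8d(y,x_l)$ for all $l<i$. Among them, choose $x_i$ with $\rr(x_i)$ at most twice the infimum, which is positive. For $l<i$, the point $x_i$ was a candidate at step $l$, so
\[
\rr(x_l)\le2\rr(x_i)<\tfrac\ep4d(x_i,x_l).
\]
The selected points therefore form a sparse set, and the process stops at a set $P$ with $\#P\le C\#Z$. Since no candidate is left, $\rr\ge\frac\ep8\dist(\cdot,P)$ on $\Sigma$. Take $W=Z\cup P$.
\end{proof}

From now on we use the decomposition of Lemma~\ref{lem: decomposition} for this $W$.

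\begin{proof}[Proof of \eqref{eq: main betti}]
Write each neck as $\{a\le d_w<a'\}$, where $d_w=d(w,\cdot)$ and $a'\ge2a$. For the infinite necks, $a=0$ and we include the center. Define
\[
T=\Sigma\cap\bigcup\big\{\tfrac54a\le d_w\le\tfrac34a'\big\},\qquad
\Omega=\overline{\Sigma\setminus T},\qquad
\Omega^+=\Sigma\setminus\bigcup\big\{\tfrac43a\le d_w\le\tfrac7{10}a'\big\},
\]
the unions being over the necks. By \eqref{eq: conical}, $d_w|_\Sigma$ has no critical points in its neck, away from $w$. Hence $\Omega$ is a compact manifold with boundary and the inclusion $\Omega\subset\Omega^+$ is a homotopy equivalence. Also, the part of $T$ in each neck is a cylinder or a cone over a level set of $d_w$, so $b(T)\le b(\partial\Omega)$. Lefschetz duality gives $b(\partial\Omega)\le b(\Omega)+b(\Omega,\partial\Omega)=2b(\Omega)$. By Mayer--Vietoris,
\[
b(\Sigma)\le b(\Omega)+b(T)+b(\partial\Omega)\le5\,b(\Omega).
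\]

The set $\Omega$ is covered by $C\#W$ blocks, counting the end shells of the necks. Moreover, $\Sigma\cap B_{D_W(y)/20}(y)\subset\Omega^+$ for every $y\in\Omega$. Fix a small $\eta>0$, and cover $\Omega$ by balls $U_i=B_{\eta D_W(y_i)}(y_i)$, $y_i\in\Omega$, such that the concentric balls of one fifth the radius are disjoint. There are at most $C\#W$ of them, each meets at most $C$ others, and they are geodesically convex. By the nerve theorem, $b(\bigcup U_i)\le C\#W$.

Glue the vertical directions of the graphs in Definition~\ref{def: r} with a partition of unity at scale $\varrho$. This gives a smooth vector field, uniformly transverse to $\Sigma$, on a neighborhood $\{\dist(\cdot,\Sigma)<c\varrho\}$. Decreasing $c$, its flow lines define a continuous retraction $\pi$ of this neighborhood onto $\Sigma$, with $d(\pi(y),y)\le C\dist(y,\Sigma)$. By \eqref{eq: varrho} and Proposition~\ref{prop: W}, if $\eta$ is small then $\pi$ is defined on $\bigcup U_i$ and maps it into $\Omega^+$. So the homotopy equivalence $\Omega\subset\Omega^+$ factors through $\bigcup U_i$, and
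\[
b(\Omega)\le b\big(\textstyle\bigcup U_i\big)\le C\#W\le C(1+\Ind(E)).
\]
This completes the proof of Theorem~\ref{thm: main}.
\end{proof}

\section{The index is comparable to the total curvature}

\begin{proof}[Proof of the first inequality in Theorem~\ref{thm: two sided}]
On a block $G$ we have $\rr\ge c\,\dist(G,W)$, so $\Sigma\cap G$ is covered by $C$ graphs of that size. Hence each block, and each shell of a neck, contributes at most $C$ to $\NN(\Sigma)$. In each neck, consider the largest shell whose scale satisfies (F), if there is one. That shell and all the smaller ones together contribute at most $C$. The remaining shells form at most $C\#W$ finite runs, and all satisfy (U). If $J$ is their number, then
\[
\NN(\Sigma)\le C\#W+CJ .
\]

Fix a large integer $\ell$. Divide each run into groups of $2\ell+1$ consecutive shells, discarding a remainder, and keep the middle shell $A(x_i,k_i)$ of each group. The number of groups is $N\ge J/(2\ell+1)-C\#W$. Put $r_i=t_{k_i}/\ep$ and $\Lambda=2^{\ell-1}\ep$. The annuli $\{r_i/\Lambda\le d(x_i,\cdot)\le\Lambda r_i\}$ lie in different groups, so they are pairwise disjoint. By (U), there are $\xi_i\ne0$ supported in $\{\ep^2r_i<d(x_i,\cdot)<r_i\}$ with $Q(\xi_i)\le-\ep\, r_i^{-n-s}\|\xi_i\|_1^2$.

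Let $i\ne j$ and $r_j\le r_i$. The sphere $\partial B_{r_j}(x_j)$ is connected and avoids the $i$-th annulus, so it lies either outside it or in its hole. Accordingly,
\[
d(x_i,x_j)\ge(\Lambda-1)r_i,\qquad\text{or}\qquad r_j\le r_i/\Lambda\ \text{ and }\ d(x_i,x_j)\le2r_i/\Lambda .
\]
In both cases, for $\Lambda$ large, the supports of $\xi_i$ and $\xi_j$ are at distance at least $\frac14\ep^2\Delta_{ij}$, and $h_{ij}\ge\Lambda$. Choose $\ell$ so that Lemma~\ref{lem: schur} applies with $\gamma=\ep$ and $\theta=\ep^2/4$. Then $N\le\Ind(E)$, and therefore $\NN(\Sigma)\le C(1+\Ind(E))$.
\end{proof}

For the opposite bound, $n$ and $s$ are arbitrary. We first show that $Q$ is coercive on each graphical patch, up to a space of bounded dimension.

\begin{lemma}\label{lem: coercive}
For every $A>0$ there is $C_A$ with the following property. Let $x_0\in\Sigma$ and $r=\varrho(x_0)/100$. The smooth functions supported in $\Sigma\cap B_r(x_0)$ contain a subspace of codimension at most $C_A$ on which
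\[
Q(\xi)\ge Ar^{-1-s}\int_\Sigma\xi^2 .
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and write $E=\{x_n<h(x')\}$ in $B_{50}$, with $|\nabla h|\le1/10$. Let $X=\eta\,\partial_n$, where $\eta$ is a cutoff between $B_{10}$ and $B_{20}$, and let $\psi=X\cdot\nu$. Then $\psi\ge0$, and $1/2\le\psi\le2$ in $B_{10}$. Write $\xi=f\psi$, and regard $f$ as a function of $x'$. By \eqref{eq: Q},
\begin{equation}\label{eq: ground}
Q(f\psi)=\iint K\big(f(x)-f(y)\big)^2\psi(x)\psi(y)+Q(f^2\psi,\psi).
\end{equation}
The first term is at least $c[f]^2$, where $[f]$ is the $H^{(1+s)/2}$ seminorm on the disc $\{|x'|<4\}$.

Let $Y=f^2(x')\chi(x_n)\partial_n$, where $\chi$ is a cutoff between $[-1,1]$ and $[-2,2]$. Then $Y\cdot\nu=f^2\psi$, and by \eqref{eq: variations} the last term in \eqref{eq: ground} equals $\iint_{E\times E^c}\LL_Y\LL_XK$. In $B_4$ the kernel $K'=\LL_XK$ obeys the derivative bounds in \eqref{eq: kernel}. Writing
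\[
Y_n(x)\partial_{x_n}K'+Y_n(y)\partial_{y_n}K'=\big(Y_n(x)-Y_n(y)\big)\partial_{x_n}K'+Y_n(y)(\partial_{x_n}+\partial_{y_n})K',
\]
we get, for $x,y\in B_4$,
\[
|\LL_Y\LL_XK|\le C\,\frac{|f^2(x')-f^2(y')|}{d(x,y)^{n+s+1}}+C\,\frac{f^2(x')+f^2(y')}{d(x,y)^{n+s}} .
\]
Since $Y$ is supported in $B_3$, the other pairs contribute at most $C\int f^2$. For $x\in E$ and $y\notin E$ in $B_4$ we have
\[
d(x,y)\ge c\big(|x'-y'|+|x_n-h(x')|+|y_n-h(y')|\big).
\]
Integrating in $x_n$ and $y_n$, and then using Young's inequality, we obtain for every $\beta>0$
\[
|Q(f^2\psi,\psi)|\le C\iint_{|x'|,|y'|<4}\frac{|f^2(x')-f^2(y')|}{|x'-y'|^{n+s-1}}+C\int f^2\le\beta[f]^2+C_\beta\int f^2 .
\]
Thus $Q(\xi)\ge c[f]^2-C\int f^2$. If $f$ has zero mean on each cube of a grid of side $t$, then $[f]^2\ge ct^{-1-s}\int f^2$. Choose $t$ small in terms of $A$.
\end{proof}

\begin{proof}[Proof of the last inequality in Theorem~\ref{thm: two sided}]
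Cover $\Sigma$ by balls $B_{r_i/2}(x_i)$, with $x_i\in\Sigma$ and $r_i=\varrho(x_i)/100$, such that the balls $B_{r_i/10}(x_i)$ are disjoint. Their number is at most $C\NN(\Sigma)$, and in particular $\NN(\Sigma)\ge c$. The balls $B_{r_i}(x_i)$ have bounded overlap. Take smooth functions $\eta_i$ supported in them, with $\sum\eta_i^2=1$ on $\Sigma$ and $|\nabla\eta_i|\le C/r_i$. By \eqref{eq: Q},
\begin{equation}\label{eq: IMS}
Q(\xi)=\sum_iQ(\eta_i\xi)-\iint K\,\omega(x,y)\,\xi(x)\xi(y),\qquad \omega(x,y)=\sum_i\big(\eta_i(x)-\eta_i(y)\big)^2 ,
\end{equation}
and $\omega(x,y)\le C\min\{1,d(x,y)^2/\varrho(x)^2\}$.

The integral of $\varrho$ over $\Sigma\cap B_{r_i}(x_i)$ is at most $Cr_i^n$. Hence $\int_{\Sigma\cap B_R(x)}\varrho\le CR^n$ for $x\in\Sigma$ and $R\ge\varrho(x)/2$. Using this on dyadic annuli, and using that $\Sigma$ is a graph in $B_{\varrho(x)/2}(x)$, we find
\[
\int_\Sigma K(x,y)\,\omega(x,y)\,\varrho(y)\,dy\le C\varrho(x)^{-s}.
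\]
Since $2|\xi(x)\xi(y)|\le\xi(x)^2\varrho(y)/\varrho(x)+\xi(y)^2\varrho(x)/\varrho(y)$, the last term in \eqref{eq: IMS} is at most $C\int_\Sigma\varrho^{-1-s}\xi^2$ in absolute value.

Now require each $\eta_i\xi$ to lie in the subspace of Lemma~\ref{lem: coercive}. This imposes at most $C\,C_A\,\NN(\Sigma)$ linear conditions, under which
\[
Q(\xi)\ge(cA-C)\int_\Sigma\varrho^{-1-s}\xi^2 .
\]
For $A$ large, $Q$ is positive definite on this subspace. Its codimension therefore bounds $\Ind(E)+\Nul(E)$.
\end{proof}

\section{Extension to surfaces with isolated singularities}

In the critical dimension the min-max surfaces are only known to be smooth outside a finite set, so we need one more statement. We denote by ${\rm Sing}(\partial E)$ the set of points near which $\partial E$ is not a $C^1$ hypersurface.

\begin{proposition}\label{prop: singular}
Let $3\le n\le n_s^*$. Let $E$ be a stationary set of finite perimeter and a viscosity solution, such that $S={\rm Sing}(\partial E)$ is finite and $\Sigma=\partial E\setminus S$ is smooth. Let $\Ind(E)<\infty$ be the index of $Q$ on $C_c^\infty(\Sigma)$. Then \eqref{eq: main area} holds, and
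\[
b(\partial E)+\#S\le C(1+\Ind(E)).
\]
\end{proposition}

\begin{proof}
Set $\rr=0$ on $S$, and use test functions with compact support in $\Sigma$. Proposition~\ref{prop: Z} is unchanged. Theorems~\ref{thm: mon} and \ref{thm: flat} apply to $E$, and \eqref{eq: lower density} extends to $S\subset\overline\Sigma$ by continuity. Three other steps need attention.

First, in Lemma~\ref{lem: BV} the field $X$ need not vanish near $S$. That lemma does apply to tame balls that avoid $S$. Summing over Whitney balls gives $\Theta(p,t)\le C$ for each $p\in S$ and all sufficiently small $t$. Let $X_t$ be $X$ multiplied by a cutoff that vanishes on $B_t(S)$ and equals $1$ outside $B_{2t}(S)$. The functions $\LL_{X_t}^2K$ and $\LL_X^2K$ agree unless one of the two points lies in $B_{2t}(S)$, and both are $O(t^{-2})K$. By \eqref{eq: interp},
\[
Q(X_t\cdot\nu)=\delta^2\Per(E)[X,X]+O(t^{n-2-s}).
\]
Apply \eqref{eq: tame} and \eqref{eq: abs} to $X_t\cdot\nu$, and let $t\to0$. The error vanishes because $n\ge3$, so Lemma~\ref{lem: BV} holds with the same constants. Then \eqref{eq: main area}, the results on conical scales, Lemma~\ref{lem: decomposition} and the bound on sparse sets follow as before, with $\partial E$ in place of $\Sigma$.

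Second, in Proposition~\ref{prop: W} we select all the points of $S$ first. They form a sparse set, so $\#S\le C\#Z$. All small dyadic scales at $p\in S$ are conical, by Corollary~\ref{cor: few}. Thus $\rr(y)\ge\frac\ep2d(y,p)$ near $p$, and the later candidates stay away from $S$. The infimum of $\rr$ over them is again positive, and we obtain $W\supset Z\cup S$ with the same properties.

Third, in the proof of \eqref{eq: main betti}, each singular point is the center of an infinite neck. So $\Omega$ is still a smooth compact manifold with boundary. The part of $T$ in that neck, with its center, is homeomorphic to the cone over a level set of $d_w$. The same argument then bounds $b(\partial E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: minmax}]
Theorem~\ref{thm: main} or Proposition~\ref{prop: singular} applies to $E_p$. By \eqref{eq: widths} and \eqref{eq: main area}, $p^{s/n}\le C(1+\Ind(E_p))^{s/n}$. The bounds on the topology and on the singular set follow from $\Ind(E_p)\le p$. The last assertions follow from Theorem~\ref{thm: two sided}.
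\end{proof}

\end{document}
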